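\documentclass{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\LL{{\mathbb L}}
\def\CP{{\mathbb{CP}}}
\def\kk{{\Bbbk}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cT{{\mathcal T}}
\def\sF{{\mathscr F}}
\def\sS{{\mathscr S}}
\def\sV{{\mathscr V}}
\def\bP{{\boldsymbol P}}
\def\bC{{\boldsymbol C}}
\def\Phat{\widehat{\boldsymbol P}}
\def\Hbar{\overline{H}}
\def\Lbar{\overline{L}}
\def\LLbar{\overline{\mathbb L}}
\def\G{{\Gamma}}
\def\unit{{\mathbf 1}}
\def\pt{{\mathrm{pt}}}
\def\pr{{\mathrm{pr}}}
\def\tr{{\mathrm{tr}}}
\def\cut{{\mathrm{cut}}}
\def\DM{{\mathrm{DM}_{\mathrm{gm}}}}
\def\MHS{{\mathsf{MHS}}}
\def\MHM{{\mathsf{MHM}}}
\def\Graph{{\mathsf{Graph}}}
\def\sfG{{\mathsf G}}
\def\sfY{{\mathsf Y}}
\def\sfZ{{\mathsf Z}}
\def\FB{{\mathsf{FB}}}
\def\FI{{\mathsf{FI}}}
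\def\bdot{{\bullet}}
\def\To{\longrightarrow}
\def\gold{\{\phantom{x},\phantom{x}\}}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pro}{Pro}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Hodge Theory and Motives of String Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, after the homology of the free loop space of a smooth complex variety is completed relative to any set of polarizable variations of Hodge structure with quasi-unipotent local monodromy, the BV operator, the loop product and coproduct, and the string bracket and cobracket are morphisms of mixed Hodge structure. The variety may have any dimension and any fundamental group, and need not be compact. For completions of geometric origin, these operations are realizations of morphisms of Voevodsky pro-motives. For a curve, the unipotent completion and degree $0$, we recover Hain's theorem on the Goldman bracket.
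\end{abstract}

\maketitle

\section{Introduction}

Write $\Lambda M$ for the space of free loops in an oriented $n$-manifold $M$, and regard $M$ as the subspace of constant loops. A bar will indicate homology relative to $M$, and a superscript $S^1$ will indicate equivariant homology for the rotation action. String topology provides five basic operations on these groups. Rotating loops gives the {\em BV operator} $B$. Intersecting the base points of two families of loops and concatenating gives the {\em loop product} $\mu$ of Chas and Sullivan \cite{cs}. Cutting a loop wherever it returns to its base point gives the {\em loop coproduct} $\nu$ of Sullivan and Goresky--Hingston \cite{gh}. Marking base points, applying $\mu$ or $\nu$, and erasing base points gives the {\em string bracket} $\gold$ and the {\em string cobracket} $\delta$ \cite{cs,cs2}. When $M$ is a surface, $H_0^{S^1}(\Lambda M)$ is the free module on the set $\lambda(M)$ of free homotopy classes of loops, and the string bracket on it is the Goldman bracket \cite{goldman}, \cite[\S7]{cs}.

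Hain \cite{hain:goldman} proved that, for a smooth complex algebraic curve $X$, the $I$-adically completed Goldman bracket
$$
\Q\lambda(X)^\wedge\otimes\Q\lambda(X)^\wedge \to \Q\lambda(X)^\wedge\otimes\Q(1)
$$
is a morphism of pro-mixed Hodge structures (pro-MHS), and asked whether it is motivic. We extend his theorem to varieties of all dimensions, to all five operations, and to all relative completions of Hodge type. We then lift the operations to Voevodsky's category.

Let $X$ be a smooth connected complex variety of dimension $d\ge1$ with fundamental group $\pi$, and let $\kk$ be $\Z$ or $\Q$. A {\em completing class} is a class $\sS$ of local systems of finitely generated $\kk$-modules on $X$ that contains $\kk$ and is closed under subquotients, extensions and the functors $\Ext^i_\kk(-,\kk)$, $i=0,1$. In Section~\ref{sec:completion} we attach to $\sS$ a completion $H_j(\Lambda X)\to H_j(\Lambda X)^\wedge_\sS$, whose target is a pro-module, together with its relative and equivariant versions. We also extend the five operations to them. The completion has the following properties (Proposition~\ref{prop:properties}).
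\begin{enumerate}
\item[(a)] $H_0(\Lambda X)^\wedge_\sS$ is the system $\kk\lambda(X)^\wedge_\sS$ of the quotients $\kk\pi/(J+[\kk\pi,\kk\pi])$, where $J$ runs over the two-sided ideals with $\kk\pi/J\in\sS$.
\item[(b)] If $\sS$ is the class of unipotent local systems, the continuous dual of $H_\bdot(\Lambda X)^\wedge_\sS$ is the cohomology of the cyclic bar construction on the cochains of $X$.
\item[(c)] If $\pi$ is finite and $\sS$ is the class of all local systems, the completion maps are isomorphisms.
\end{enumerate}

For a set $\sV$ of $\Q$-local systems, let $\langle\sV\rangle$ be the class of local systems each of whose Jordan--H\"older factors is trivial or occurs in a member of $\sV$. We say that $\sS$ is of {\em Hodge type} if $\sS=\langle\sV\rangle$, where $\sV$ is a set of polarizable variations of $\Q$-Hodge structure with quasi-unipotent local monodromy. The empty set gives the $I$-adic completion. The tensor powers of one variation give the relative Malcev completion.

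\begin{bigtheorem}
\label{thm:hodge}
Suppose that $X$ is a smooth connected complex variety of dimension $d$ and that $\sS$ is of Hodge type. The completed homology groups $H_j$, $\Hbar_j$, $H_j^{S^1}$, $\Hbar_j^{S^1}$ of $\Lambda X$ have canonical pro-MHS, for which the maps
\begin{align*}
B &: H_j \to H_{j+1},\\
\mu &: H_i\otimes H_j \to H_{i+j-2d}\otimes\Q(d),\\
\nu &: \Hbar_k \to \bigoplus_{i+j=k+1-2d}\Hbar_i\otimes\Hbar_j\otimes\Q(d),\\
\gold &: H^{S^1}_i\otimes H^{S^1}_j \to H^{S^1}_{i+j+2-2d}\otimes\Q(d),\\
\delta &: \Hbar^{S^1}_k \to \bigoplus_{i+j=k+2-2d}\Hbar^{S^1}_i\otimes\Hbar^{S^1}_j\otimes\Q(d)
\end{align*}
are morphisms. When $\sS$ is the unipotent class, the pro-MHS on $H_0=\Q\lambda(X)^\wedge$ is the one used in \cite{hain:goldman}.
\end{bigtheorem}

Hain's theorem is the fourth line with $d=1$, $i=j=0$ and $\sS$ unipotent. For finite fundamental groups no completion is needed.

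\begin{bigcorollary}
\label{cor:finite}
If $\pi$ is finite, the rational homology groups of $\Lambda X$ (ordinary, relative and equivariant) have canonical MHS, and the five operations are morphisms of MHS with the twists above.
\end{bigcorollary}

Now suppose that $X$ is defined over a subfield $K$ of $\C$. For a set $\sF$ of smooth projective $K$-morphisms $f:Y\to X$, put $\langle\sF\rangle=\langle R^if_\ast\Q : f\in\sF,\ i\ge0\rangle$. We call $\sS$ {\em geometric} in each of the following cases:
\begin{enumerate}
\item[(G1)] $\kk=\Q$ and $\sS=\langle\sF\rangle$;
\item[(G2)] $\kk=\Z$ and $\sS$ is the unipotent class;
\item[(G3)] $\kk=\Z$, the set $\sF$ contains all finite \'etale covers of $X$, and $\sS$ consists of the $V$ with $V\otimes\Q\in\langle\sF\rangle$.
\end{enumerate}
In case (G3), the reductions of $\Z\lambda(X)^\wedge_\sS$ modulo the positive integers form the profinite completion $\varprojlim\,(\Z/n)[G/\text{conjugacy}]$, where $G$ runs over the finite quotients of $\pi$. Let $\DM(K,\kk)$ be the stable $\infty$-category of Voevodsky's geometric motives.

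\begin{bigtheorem}
\label{thm:motive}
Suppose that $\sS$ is geometric. There are a pro-object $\LL$ of $\DM(K,\kk)$ with a circle action, an equivariant map to $\LL$ from the motive of $X$, with cone $\LLbar$, and morphisms
$$
\mu:\LL\otimes\LL\to\LL(d)[2d],\qquad
\nu:\LLbar\to\LLbar\otimes\LLbar(d)[2d-1],
$$
whose Betti realization is the $\sS$-completed chain complex of $\Lambda X$ with its circle action, constant loops, product and coproduct. All five completed operations are therefore realizations of morphisms of pro-motives.
\end{bigtheorem}

For the Goldman bracket itself, the two theorems say the following.

\begin{bigcorollary}
\label{cor:curve}
If $X$ is a curve, the Goldman bracket extends continuously to $\kk\lambda(X)^\wedge_\sS$ for every completing class $\sS$. If $\sS$ is of Hodge type, then $\Q\lambda(X)^\wedge_\sS\otimes\Q(-1)$ is a Lie algebra in pro-MHS. If $\sS$ is geometric, the completed bracket is the map induced on $H_0$ by a morphism $\LL\otimes\LL\to\LL(1)$ in $\Pro\DM(K,\kk)$.
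\end{bigcorollary}

\subsection{Splittings and conjugate varieties}

Each theorem has a consequence whose statement is topological.

\begin{bigcorollary}
\label{cor:split}
If $\sS$ is of Hodge type, the completed homology groups of $\Lambda X$ are isomorphic over $\Q$ to their associated weight gradeds, by isomorphisms that respect all five operations.
\end{bigcorollary}

\begin{bigcorollary}
\label{cor:conjugate}
Suppose that $\sigma$ is an automorphism of $\C$ and that $X$ and $X^\sigma$ have finite fundamental groups. For each prime $\ell$ there is an isomorphism $H_\bdot(\Lambda X;\F_\ell)\cong H_\bdot(\Lambda X^\sigma;\F_\ell)$ that preserves the homology of the constant loops, commutes with $B$, and commutes with $\mu$ and $\nu$ up to a non-zero scalar.
\end{bigcorollary}

The assertion about $\nu$ should be compared with the fact that the loop coproduct is not a homotopy invariant of manifolds with finite fundamental group \cite{naef,nrw}.

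\subsection{Earlier work}

The closest results are \cite{hain:goldman} and its sequel \cite{hain:turaev} on the framed Turaev cobracket. Both concern the unipotent completion of a curve and use iterated integrals. Mixed Hodge structures on bar constructions, relative completions and relative Malcev homotopy types were constructed in \cite{hain:dht}, \cite{hain:malcev} and \cite{pridham}. Motivic structures on unipotent fundamental groups are due to Beilinson and Deligne--Goncharov \cite{dg}. Jacobsen \cite{jacobsen} treats relative completions using Nori motives. For closed simply connected manifolds, the real loop product and coproduct have algebraic models \cite{nw}.

Several of the ideas that we use are borrowed. The universal property of the path local system is a derived form of the one in \cite{hz}. The loop product is written in the manner of Cohen and Jones \cite{cj}. Viewing the coproduct as a relative intersection with the diagonal, with coefficients in local systems on $M\times M$, follows \cite{nw,nrw,ns}. The model of $BS^1$ by polygons is due to Kontsevich and Igusa \cite[\S1]{igusa}. The two observations that drive our proof are these. The universal property of the completed path object amounts to the invertibility of certain maps, so every realization preserves it (Proposition~\ref{prop:universal}). The coproduct is the difference of two splittings of one exact triangle, so it involves no choice of homotopy (Section~\ref{sec:coproduct}).

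\subsection{What is not proved}

We do not verify the identities among the operations, such as the Jacobi identity, in $\Pro\DM$. On completed homology they are inherited from topology whenever the uncompleted homology is dense, as in Corollaries~\ref{cor:finite} and~\ref{cor:curve}. We compare our MHS with those of \cite{hain:dht} only in degree $0$. We do not treat the Kawazumi--Kuno action, or rational classes $\sS$ that are not of Hodge type.

\subsection{Outline}

Section~\ref{sec:theories} lists the few properties of sheaves on the powers of $X$ that are needed, and introduces ``path kernels''. In Sections~\ref{sec:circle} and~\ref{sec:operations} we build the five operations from an arbitrary path kernel, and check that the path fibration gives the classical ones. Section~\ref{sec:completion} constructs the completed path kernel. The facts that we need about Hodge modules and motives are recalled in Section~\ref{sec:background}, and the proofs are completed in Section~\ref{sec:proofs}.

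\section{Notation and Conventions}

From now on, $X$ is a smooth, separated, geometrically connected variety of dimension $d\ge1$ over $K\subseteq\C$, and $M=X(\C)$ has its complex orientation. It has the homotopy type of a finite complex. The space called $\Lambda X$ above is $\Lambda M$. The diagonal is $\Delta:X\to X^2$.

Complexes are graded homologically, so that $H_j(A[n])=H_{j-n}(A)$. The singular chain complex of a space $W$, with coefficients in $\kk$, is $C(W)$. Definitions of the five operations in the literature differ by signs that depend only on degrees. These do not affect our results, and we identify operations up to such signs.

Categories are $\infty$-categories \cite{htt,ha}. Mapping spaces are written $\Map$, and equality of morphisms means equality in the homotopy category. A {\em thick} subcategory of a stable category is a full subcategory closed under shifts, cones and retracts. If $\cA$ is stable and symmetric monoidal, so is $\Pro\cA$. Functors, tensor products and adjunctions extend to pro-objects levelwise. When $\cA$ is small, each functor from $\cA$ to spaces that preserves finite limits is corepresented by a unique pro-object \cite[\S5.3.5]{htt}.

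\section{Path Spaces and Sheaf Theories}
\label{sec:theories}

\subsection{Sheaf theories}

A map of finite sets $S'\to S$ induces a morphism $f:X^S\to X^{S'}$. These are the only morphisms that occur in this section.

\begin{definition}
A {\em sheaf theory} is a functor $S\mapsto\cD(X^S)$, $f\mapsto f^\ast$, from finite sets to stable symmetric monoidal categories and exact symmetric monoidal functors, with the following properties and data.
\begin{enumerate}
\item[(T1)] For each projection $p:X^S\to X^{S'}$, where $S'\subseteq S$, the functor $p^\ast$ has a left adjoint $p_\#$ that satisfies base change and the projection formula.
\item[(T2)] The functor $\Delta^\ast$ has a fully faithful right adjoint $\Delta_\ast$ that satisfies the projection formula.
\item[(T3)] An object $T$ of $\cD(\pt)$ and a morphism $\tau:\Delta_\ast\unit\to T$ in $\cD(X^2)$ are given.
\end{enumerate}
Here, and below, an object of $\cD(\pt)$ and its pullbacks have the same name. A {\em realization} $R:\cD\to\cD'$ is a natural transformation for which the canonical maps $p_\#R\to Rp_\#$ and $R\Delta_\ast\to\Delta_\ast R$ are isomorphisms, together with an isomorphism $RT\cong T'$ that takes $R\tau$ to $\tau'$.
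\end{definition}

If $\cD$ is a sheaf theory, so is $\Pro\cD$. Realizations extend to pro-objects.

The {\em homology} of $F\in\cD(X^S)$ is $h(F)=p_\#F$, where $p:X^S\to\pt$. Let $\Tot\cD$ be the category of pairs $(X^S,F)$, in which a morphism to $(X^{S'},F')$ consists of $f:X^S\to X^{S'}$ and a map $F\to f^\ast F'$. Formally, it is the cartesian fibration classified by $\cD$. Homology is left adjoint to the inclusion of $\cD(\pt)$ in $\Tot\cD$, so it is a functor on $\Tot\cD$. In particular, there are natural maps $h(f^\ast F)\to h(F)$. Property (T1) gives the K\"unneth formula $h(F\boxtimes F')\cong h(F)\otimes h(F')$.

For $F\in\cD(X)$, define the {\em Thom map}
$$
\theta:h(\Delta_\ast F)\to h(F)\otimes T
$$
as the adjoint of the composite
$$
\Delta_\ast F\to\Delta_\ast h(F)\cong h(F)\otimes\Delta_\ast\unit\overset{1\otimes\tau}{\To}h(F)\otimes T.
$$
Realizations commute with $h$ and with $\theta$.

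\subsection{The Betti theory}
\label{sec:betti}

Let $\cB(X^S)$ be the derived category of all sheaves of $\kk$-modules on $M^S$. The functor $p_\#$ is $p_!$ shifted by the relative dimension. Take $T=\kk[2d]$, and let $\tau\in H^{2d}(M^2,M^2-\Delta)$ be the Thom class. This is a sheaf theory.

Locally constant complexes on a manifold are the same as functors from its homotopy type to $D(\kk)$ \cite[App.~A]{ha}, and on them $h$ is the colimit. So a fibration $W\to M^S$ gives a locally constant complex $\bC(W)$ whose stalks are the chain complexes of the fibers. This construction commutes with pullback, takes fiber products to tensor products, and satisfies $h(\bC(W))=C(W)$ naturally.

Fix an open tubular neighbourhood $r:N\to M$ of the diagonal. If $F$ is locally constant on $M$, then $\Delta_\ast F=r^\ast F\otimes\Delta_\ast\unit$ on $N$. Hence
\begin{equation}
\label{eqn:thom}
h(\Delta_\ast F)=C(N,N-\Delta;r^\ast F),
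\end{equation}
and $\theta$ is cap product with $\tau$ followed by $r$. That is, $\theta$ is the Thom isomorphism.

\subsection{Path kernels}

A {\em pointed kernel} in $\cD$ is an object $P$ of $\cD(X^2)$ with a map $u:\unit\to\Delta^\ast P$. We write $P_{ab}$ for the pullback of $P$ along the coordinates $(a,b):X^S\to X^2$.

Let $p:X\times X\times X^S\to X\times X^S$ forget the second factor, and let $i=\Delta\times\mathrm{id}$ be its section. For $F\in\cD(X\times X^S)$, let $F_{2S}$ be its pullback along the projection that forgets the first factor. Set
$$
P\star F=p_\#(P_{12}\otimes F_{2S}).
$$
There is a natural map
$$
\eta_F:F\overset{u\otimes1}{\To}i^\ast(P_{12}\otimes F_{2S})\To i^\ast p^\ast(P\star F)=P\star F.
$$

\begin{definition}
A pointed kernel is a {\em path kernel} if $u$ has a left inverse and $\eta_P:P\to P\star P$ is an isomorphism.
\end{definition}

The basic example is $\bP=\bC(PM)$, where $PM\to M^2$ is the path fibration and $u$ is induced by the constant paths.

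\begin{proposition}
\label{prop:paths}
The pointed kernel $\bP$ is a path kernel, and $\eta_F:F\to\bP\star F$ is an isomorphism for all locally constant $F$. For each locally constant $V$ on $M^2$, the map $u$ induces an equivalence
$$
\Map(\bP,V)\simeq\Map(\unit,\Delta^\ast V).
$$
\end{proposition}

\begin{proof}
The stalk of $\bP\star F$ at $(x,z)$ is the chain complex of the space of paths starting at $x$, with coefficients in the pullback of $F|_{M\times\{z\}}$ along the endpoint map. That space contracts to the constant path, so $\eta_F$ is an isomorphism. The projection $\Lambda M\to M$ gives a left inverse of $u$. The last assertion holds because $\Map(\bP,V)$ is the space of derived sections of $V$ over $PM$, and $M\to PM$ is a homotopy equivalence.
\end{proof}

\section{Graphs and the Circle Action}
\label{sec:circle}

\subsection{The graph functor}

Graphs are finite and directed. They may have loops and multiple edges. A morphism $\G\to\G'$ takes vertices to vertices, and either takes an edge to an edge, preserving source and target, or collapses it to a vertex. Each edge of $\G'$ is required to be the image of exactly one edge of $\G$. Call this category $\Graph$.

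Given a pointed kernel $P$ and a graph $\G$ with vertex set $S$, put
$$
P_\G=\bigotimes_{e:a\to b}P_{ab}\in\cD(X^S),\qquad \Phi_P(\G)=h(P_\G).
$$
We need $\Phi_P$ to be a functor on $\Graph^{\mathrm{op}}$. The coherence that this requires comes from a universal property.

Let $\sfG(S)$ be the ordinary category of graphs with vertex set $S$, whose morphisms are the injections of edge sets that preserve source and target and omit only loops. It is symmetric monoidal under disjoint union of edge sets, and is covariant in $S$. Pointed kernels, and the category $\Tot$, make sense for any functor from finite sets to symmetric monoidal categories. The graph with a single edge $1\to2$ is a pointed kernel in $\sfG$, and $\Tot\sfG=\Graph^{\mathrm{op}}$.

\begin{lemma}
\label{lem:free}
For every functor $\cD$ from finite sets to symmetric monoidal categories, evaluation on this pointed kernel is an equivalence from the space of natural symmetric monoidal functors $\sfG\to\cD$ to the space of pointed kernels in $\cD$.
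\end{lemma}

\begin{proof}
Let $\FB$ and $\FI$ be the categories of finite sets with bijections and with injections. They are the free symmetric monoidal categories on an object, and on an object with a map from the unit \cite[\S\S2.1.3, 2.2.4]{ha}. Finite coproducts of symmetric monoidal categories are products. So the left adjoint of evaluation at a set $S_0$ takes $\cA$ to the functor $S\mapsto\cA^{\Hom(S_0,S)}$. It follows that pointed kernels are corepresented by the pushout of
$$
\FB^{S\times S}\longleftarrow\FB^{S}\To\FI^{S},
$$
which is computed separately for each $S$. The left-hand map is the inclusion of the coproduct summand indexed by the diagonal. The pushout is therefore $\FB^{S\times S-\Delta}\times\FI^S=\sfG(S)$.
\end{proof}

A pointed kernel thus gives a functor
$$
\Phi_P:\Graph^{\mathrm{op}}=\Tot\sfG\To\Tot\cD\overset{h}{\To}\cD(\pt).
$$
It is preserved by realizations. A morphism of pointed kernels induces a natural transformation, as one sees by applying the lemma to the categories of arrows in the $\cD(X^S)$.

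The lemma also applies to the categories of fibrations over the $M^S$, with fiber product. The functor that takes $\G$ to the mapping space $M^{|\G|}$, fibered over $M^S$, is natural and symmetric monoidal. Its pointed kernel is $PM$. Composing with $\bC$ and using uniqueness, we get an isomorphism of functors
\begin{equation}
\label{eqn:mapping}
\Phi_{\bP}(\G)\cong C(M^{|\G|}).
\end{equation}

\subsection{Polygons}

For $n\ge1$, let $Z_n$ be the oriented cycle with $n$ edges. Let $\sfZ$ be the full subcategory of $\Graph$ on these cycles. Its morphisms are composites of edge contractions and isomorphisms. They realize to homotopy equivalences of degree $1$, so $\G\mapsto|\G|$ is an oriented circle fibration over the classifying space $B\sfZ$. The next lemma is essentially in \cite[\S1]{igusa}. We prove it in the form that we need.

\begin{lemma}
\label{lem:BS1}
The classifying map $B\sfZ\to BS^1$ of this fibration is an equivalence.
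\end{lemma}

\begin{proof}
We must show that the total space is contractible. The space $|\G|$ is naturally the nerve of the category whose objects are the cells of $\G$, with one arrow from each edge to each of its two ends. By Thomason's theorem, the total space is the classifying space of the resulting category $\sfY$ of pairs $(\G,c)$, where $c$ is a cell of $\G$.

Let $o$ be the object consisting of $Z_1$ and its edge. Let $\sfY'$ be the full subcategory on the remaining objects, and $\sfY''$ the one on those for which $c$ is a vertex. Cutting at $c$ shows that $\sfY''$ is opposite to the category of non-empty finite linear orders and injections, which is contractible.

Suppose that $e$ is an edge of $Z_n$, where $n\ge2$. A map from $(Z_n,e)$ to an object of $\sfY''$ is given by the non-empty set of uncontracted edges and, if $e$ is among them, a choice of one of its ends. The category of these maps is the face poset of the join of $S^0$ with an $(n-2)$-simplex, and is contractible. By Quillen's Theorem~A, $\sfY'$ is contractible.

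The object $o$ has no endomorphism but the identity, and no other object maps both to and from it. So $B\sfY$ is obtained from $B\sfY'$ by attaching the cone on the join of $B(\sfY'/o)$ and $B(o/\sfY')$. The category $\sfY'/o$ consists of the cycles of length at least $2$ with a marked edge that is never contracted. It too is opposite to the category of non-empty finite linear orders and injections. The join is thus contractible, and so is $B\sfY$.
\end{proof}

\begin{lemma}
\label{lem:invert}
If $P$ is a path kernel, then $\Phi_P$ inverts every morphism of $\sfZ$.
\end{lemma}

\begin{proof}
It is enough to treat the contraction of one edge $e:a\to b$ of $\G=Z_n$, where $n\ge2$. Let $b\to c$ be the next edge, and let $p$ forget the coordinate $b$. Then $P_\G=P_{ab}\otimes P_{bc}\otimes p^\ast F$, where $F$ is the tensor product over the other edges. By (T1), $p_\#P_\G=(P\star P)_{ac}\otimes F$. The contraction corresponds to the section $x_b=x_a$ of $p$. So the map $\Phi_P(\G/e)\to\Phi_P(\G)$ is obtained by applying $h$ to the isomorphism
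$$
(\eta_P)_{ac}\otimes1:P_{ac}\otimes F\to(P\star P)_{ac}\otimes F.
$$
\end{proof}

\subsection{The loop object}

For a path kernel $P$, set
$$
L=\Delta^\ast P,\quad \Lbar=\cone(u),\quad
\LL(P)=h(L)=\Phi_P(Z_1),\quad \LLbar(P)=h(\Lbar).
$$
By Lemmas~\ref{lem:BS1} and~\ref{lem:invert}, the restriction of $\Phi_P$ to $\sfZ^{\mathrm{op}}$ factors through a functor on $BS^1=\CP^\infty$. This is a circle action on $\LL(P)$. The graph with one vertex and no edges is terminal in $\Graph$. So $h(\unit_X)\to\LL(P)$ is equivariant for the trivial action on its source, and $\LLbar(P)$ also has a circle action. By (\ref{eqn:mapping}) and Lemma~\ref{lem:BS1}, $\LL(\bP)$ is $C(\Lambda M)$ with the rotation action, and $\LLbar(\bP)$ is $C(\Lambda M,M)$.

Suppose that $A$ is an object of a stable category with a circle action. Let $A_{(m)}$ be its colimit over $\CP^m$, which is a finite colimit. There are natural maps
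$$
\pr:A=A_{(0)}\to A_{(m)},\qquad \tr:A_{(m)}[1]\to A,\qquad B=\tr\circ\pr:A[1]\to A.
$$
The map $\tr$ is the usual transfer. To define it, tensor $A$ with the equivariant stable map $\Sigma S^0\to S^1_+$ dual to $S^1_+\to S^0$. Taking colimits gives $A_{(m)}[1]\to S^{2m+1}_+\otimes A$, and we project to $A$. All of this is preserved by exact functors.

The cone of $A_{(m)}\to A_{(m+1)}$ is $A[2m+2]$. So if $A$ is a complex, or a pro-complex, with no homology in negative degrees, then $H_j^{S^1}(A):=H_j(A_{(m)})$ is independent of $m\ge j/2$. For $A=C(\Lambda M)$ this is equivariant homology, the maps $\pr$ and $\tr$ erase and mark the base point, and $B$ is the BV operator.

\section{The Product and the Coproduct}
\label{sec:operations}

Fix a path kernel $P$ in a sheaf theory, and write $\LL=\LL(P)$. Put $E=P_{12}\otimes P_{21}$, so that
$$
h(E)=\Phi_P(Z_2),\qquad \Delta^\ast E=L\otimes L.
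$$
Since $B\sfZ$ is simply connected, the two contractions $Z_2\to Z_1$ induce the same isomorphism $\iota:\LL\to h(E)$.

\subsection{The product}

Define $\mu:\LL\otimes\LL\to\LL\otimes T$ to be the composite
$$
h(L\boxtimes L)\to h\big(\Delta_\ast(L\otimes L)\big)\overset{\theta}{\to}h(L\otimes L)\otimes T\to h(E)\otimes T\overset{\iota^{-1}}{\To}\LL\otimes T.
$$

Suppose that $P=\bP$. By Section~\ref{sec:betti}, the first two maps are the Thom collapse from $\Lambda M\times\Lambda M$ to the space $\Lambda M\times_M\Lambda M$ of figure eights, followed by the Thom isomorphism. By (\ref{eqn:mapping}), the last two are induced by concatenation. So $\mu$ is the loop product \cite{cj}, \cite[\S2.2]{nrw}.

\subsection{The coproduct}
\label{sec:coproduct}

Set
$$
Q=\Lbar\otimes\Lbar,\qquad E'=\fib(E\to\Delta_\ast Q),
$$
where the map is adjoint to $L\otimes L\to Q$. By (T2), $\Delta^\ast E'$ is the fiber of $L\otimes L\to Q$. This fiber is the pushout of $\unit\otimes L\leftarrow\unit\to L\otimes\unit$. The two copies of $L$ give two maps
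$$
s_0,s_1:\LL\to h(\Delta^\ast E')\to h(E'),
$$
which agree on $h(\unit_X)$. In the exact triangle
$$
h(\Delta_\ast Q)[-1]\overset{\partial}{\To}h(E')\overset{q}{\To}h(E),
$$
the composites $qs_0$ and $qs_1$ are induced by the two contractions $Z_2\to Z_1$. So both equal the isomorphism $\iota$. It follows that the triangle splits, and that there is a {\em unique} morphism
\begin{equation}
\label{eqn:c}
c:\LL\to h(\Delta_\ast Q)[-1]\quad\text{with}\quad\partial c=s_1-s_0.
\end{equation}
Since $\partial$ is a split monomorphism, $c$ vanishes on $h(\unit_X)$. Since $u$ has a left inverse, $c$ factors uniquely through $\LLbar$. Define $\nu$ to be the composite
$$
\LLbar[1]\overset{c}{\To}h(\Delta_\ast Q)\overset{\theta}{\To}h(\Lbar\otimes\Lbar)\otimes T\To h(\Lbar\boxtimes\Lbar)\otimes T=\LLbar\otimes\LLbar\otimes T.
$$

\begin{proposition}
\label{prop:coproduct}
When $P=\bP$, the map $\nu$ is the loop coproduct.
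\end{proposition}

\begin{proof}
We first recall the definition from \cite{hw} and \cite[\S2.2]{nrw}. It does not use compactness of $M$. Let $W=M^{|Z_2|}$, so that $E=\bC(W)$. Let $W_\Delta$ be the part of $W$ over the diagonal. Let $W_0=\Lambda M\cup_M\Lambda M$ be the subspace of figure eights with a constant lobe. Cutting a loop at the times $0$ and $t$ defines a map of pairs $\Lambda M\times([0,1],\{0,1\})\to(W,W_0)$, and hence a map
$$
\cut:C(\Lambda M)[1]\to C(W,W_0).
$$
Choose a disk bundle $D\subset N$ that is closed in $M^2$, and a fiber homotopy equivalence $W|_N\to r^\ast W_\Delta$ that is the identity over the diagonal. Dividing by the chains over $M^2-D$, excising, and applying this equivalence gives a map
$$
\rho:C(W,W_0)\to C\big(r^\ast W_\Delta,\ r^\ast W_0\cup(r^\ast W_\Delta)|_{N-D}\big).
$$
The Thom isomorphism identifies the target of $\rho$ with $C(W_\Delta,W_0)[2d]$. The loop coproduct, lifted to $C(\Lambda M)$, is $\rho\circ\cut$ followed by the Thom isomorphism and by the map induced by $W_\Delta\subset\Lambda M\times\Lambda M$.

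We now translate. The inclusion $M\to\Lambda M$ is a closed cofibration, so $C(W_0)=h(\Delta^\ast E')$ and $C(W_\Delta,W_0)=h(Q)$. By (\ref{eqn:thom}), the target of $\rho$ is
$$
C(N,N-D;r^\ast Q)=h(\Delta_\ast Q),
$$
and the Thom isomorphism is $\theta$. (There is no ambiguity in passing from $W_\Delta$ to the pair, as $Q$ is a direct summand of $L\otimes L$.) The sheaf $\Delta_\ast Q$ vanishes over $M^2-D$, and over $N$ the map $E\to\Delta_\ast Q$ factors as
$$
E\cong r^\ast(L\otimes L)\to r^\ast Q\to\Delta_\ast Q.
$$
These are the steps in the definition of $\rho$. So $\rho$ is the natural map
$$
\cone\big(h(\Delta^\ast E')\to h(E)\big)\To\cone\big(h(E')\to h(E)\big)=h(\Delta_\ast Q).
$$
In particular, $\partial\rho$ is the connecting map of the pair $(W,W_0)$ followed by the map $h(\Delta^\ast E')\to h(E')$. The composite of $\cut$ with the connecting map is, up to sign, the difference of the two inclusions of $\Lambda M$ in $W_0$. Therefore $\partial\circ\rho\circ\cut=\pm(s_1-s_0)$. The uniqueness in (\ref{eqn:c}) gives $\rho\circ\cut=\pm c$, and the result follows.
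\end{proof}

\subsection{The bracket and cobracket}

For each $m\ge0$, define
\begin{align*}
\gold=\pr\circ\mu\circ(\tr\otimes\tr)&:\LL_{(m)}\otimes\LL_{(m)}\to\LL_{(m)}\otimes T[-2],\\
\delta=(\pr\otimes\pr)\circ\nu\circ\tr&:\LLbar_{(m)}\to\LLbar_{(m)}\otimes\LLbar_{(m)}\otimes T[-2].
\end{align*}

\begin{proposition}
\label{prop:natural}
The objects $\LL(P)$ and $\LLbar(P)$, their circle actions, and the maps $B$, $\mu$, $\nu$, $\gold$, $\delta$ are preserved by realizations. They are natural for morphisms of pointed kernels between path kernels. For $P=\bP$ they induce the five operations of string topology.
\end{proposition}

\begin{proof}
Apart from $c$, everything is built from $\Phi_P$, tensor products, finite limits and colimits, the adjunctions in (T1) and (T2), and $\tau$. Realizations preserve these, and they are functorial in $(P,u)$. The same is then true of $c$, and of its factorization through $\LLbar$, by their uniqueness. The last assertion was proved above for $B$, $\mu$ and $\nu$. For $\gold$ and $\delta$ it is then the definition.
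\end{proof}

\section{Completion}
\label{sec:completion}

\subsection{The universal path kernel}

Let $\cD$ be a sheaf theory. An essentially small thick subcategory $\cC$ of $\cD(X)$ is {\em admissible} if it contains $\unit$, consists of dualizable objects, is closed under duals, and contains $A\otimes h(A'\otimes A'')$ for all $A,A',A''\in\cC$.

Let $\cC_2\subseteq\cD(X^2)$ be the thick subcategory generated by the objects $A\boxtimes A'$ with $A,A'\in\cC$. The functor $V\mapsto\Map(\unit,\Delta^\ast V)$ on $\cC_2$ preserves finite limits. Let $P_\cC\in\Pro\cC_2$ be the pro-object that corepresents it. The universal element makes $P_\cC$ a pointed kernel in $\Pro\cD$.

\begin{lemma}
\label{lem:criterion}
For a pointed kernel $P\in\Pro\cC_2$, the following are equivalent:
\begin{enumerate}
\item the map $\Map(P,V)\to\Map(\unit,\Delta^\ast V)$ is an equivalence for all $V\in\cC_2$, so that $P\cong P_\cC$ as a pointed kernel;
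\item the map $\eta_A:A\to P\star A$ is an isomorphism for all $A\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T1), $(A'\boxtimes A'')\star A=A'\otimes h(A''\otimes A)$. So $P\star A$ lies in $\Pro\cC$, and $\eta_A$ is an isomorphism if and only if it induces an equivalence on maps to every $A'\in\cC$. Adjunction and duality give
$$
\Map(P\star A,A')=\Map(P,A'\boxtimes A^\vee),\qquad
\Map(A,A')=\Map\big(\unit,\Delta^\ast(A'\boxtimes A^\vee)\big).
$$
Precomposition with $\eta_A$ takes a map $\psi:P\otimes p_2^\ast A\to p_1^\ast A'$ to $\Delta^\ast\psi\circ(u\otimes1)$. It is thus the map in (1) for $V=A'\boxtimes A^\vee$. These objects are closed under shifts and generate $\cC_2$, and the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:universal}
The pointed kernel $P_\cC$ is a path kernel. If $R:\cD\to\cD'$ is a realization, and $\cC'\subseteq\cD'(X)$ is admissible and is generated as a thick subcategory by $R\cC$, then $RP_\cC\cong P_{\cC'}$ canonically as pointed kernels.
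\end{proposition}

\begin{proof}
Write $P=P_\cC$. The identity of $\unit_X$ corresponds to a map $P\to\unit$, whose restriction to the diagonal is a left inverse of $u$. By (T1), $\eta_{A\boxtimes A'}=\eta_A\boxtimes1$. So Lemma~\ref{lem:criterion} implies that $\eta_F$ is an isomorphism for all $F\in\cC_2$. Passing to the limit, the same holds for $F\in\Pro\cC_2$, and in particular for $F=P$.

The pointed kernel $RP$ lies in $\Pro\cC'_2$. Since $R$ commutes with $\star$ and $\eta$, the map $A'\to RP\star A'$ is an isomorphism for $A'\in R\cC$. The objects $A'$ with this property form a thick subcategory, which must then contain $\cC'$. Now apply Lemma~\ref{lem:criterion} in $\cD'$.
\end{proof}

\subsection{Completed string topology}

Let $\sS$ be a completing class. Let $\cC_\sS\subset\cB(X)$ consist of the bounded complexes whose homology sheaves lie in $\sS$. Its objects are locally constant with perfect stalks, and hence dualizable. It is closed under duals, and under tensoring with perfect complexes of $\kk$-modules. As $M$ has the homotopy type of a finite complex, $h(A'\otimes A'')$ is perfect for $A',A''\in\cC_\sS$. So $\cC_\sS$ is admissible.

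\begin{definition}
Set $\Phat=P_{\cC_\sS}$. The {\em $\sS$-completed chain complex} of $\Lambda M$ is $\LL(\Phat)$. The completed homology groups are the ordinary and equivariant homology pro-modules of $\LL(\Phat)$ and $\LLbar(\Phat)$. The completed operations are those of the path kernel $\Phat$.
\end{definition}

By Proposition~\ref{prop:paths}, there is a unique morphism of pointed kernels $\bP\to\Phat$. It induces the completion maps, and these respect the five operations by Proposition~\ref{prop:natural}.

The completion has a more concrete description. Let $\cC_\sS^+$ be the category of bounded locally constant complexes $V$ on $M^2$ whose restrictions $V_x$ to the slices $\{x\}\times M$ lie in $\cC_\sS$. It contains $(\cC_\sS)_2$ and is closed under the truncations $V\mapsto V_{\le n}$ and $V\mapsto V_{\ge n}$.

\begin{lemma}
\label{lem:concrete}
The map $\Map(\Phat,V)\to\Map(\bP,V)$ is an equivalence for all $V\in\cC_\sS^+$. Consequently, $H_j(\Lambda M)^\wedge_\sS$ is the system of modules $H_j(M;\Delta^\ast V)$ indexed by all maps $\bP\to V$ with $V\in\cC_\sS^+$.
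\end{lemma}

\begin{proof}
For $A\in\cC_\sS$, the map $\bP\star A\to\Phat\star A$ is an isomorphism, because $\eta_A$ is an isomorphism for both kernels. Take stalks at $x$, and then maps to $\kk$. This shows that $\Map(\Phat_x,A^\vee)\to\Map(\bP_x,A^\vee)$ is an equivalence. We may take $A^\vee=V_x$.

For locally constant complexes, $\Map(V',V)$ is the limit of the spaces $\Map(V'_x,V_x)$ over the homotopy type of $M$. This is a finite limit, so it commutes with the filtered colimit that computes maps out of $\Phat$. The lemma follows.
\end{proof}

\begin{proposition}
\label{prop:properties}
The pro-complex $\LL(\Phat)$ is represented by complexes with no homology in negative degrees. Statements {\rm (a), (b)} and {\rm (c)} of the Introduction hold.
\end{proposition}

\begin{proof}
Every map $\bP\to V$ lifts uniquely to $V_{\ge0}$. By Lemma~\ref{lem:concrete}, $\Phat$ is therefore represented by complexes in degrees $\ge0$, which gives the first assertion. The lemma also shows that $\Phat_{\le n}$ and $\bP_{\le n}$ corepresent the same functor on the objects of $\cC_\sS^+$ that lie in degrees $\le n$. Note that $H_j(M;\Delta^\ast V)$ depends only on $V_{\le n}$ when $j\le n$.

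(a) The local system $\bP_{\le0}$ is the bimodule $\kk\pi$. Its quotients that lie in $\cC_\sS^+$ are the $\kk\pi/J$ that lie in $\sS$. So $\Phat_{\le0}$ is the system of these quotients. Their coinvariants under conjugation are the modules $\kk\pi/(J+[\kk\pi,\kk\pi])$.

(b) Let $A$ be the $E_\infty$-algebra of cochains on $M$. For the unipotent class, $\cC_\sS$ and $(\cC_\sS)_2$ are generated by their unit objects. Derived global sections identify them with the perfect modules over $A$ and over $A\otimes A$, and identify $\Delta^\ast$ with extension of scalars. The dual of $\Phat$ is the ind-object that represents $V\mapsto\Map(\Delta^\ast V,\unit)$, so it is the $A\otimes A$-module $A$. The continuous dual of $h(\Delta^\ast\Phat)$ is thus the derived tensor product $A\otimes_{A\otimes A}A$. This is the cyclic bar construction.

(c) If $\pi$ is finite, the universal cover of $M$ has the homotopy type of a finite complex. By Serre's theorem, each homology group of the based loop space of $M$ is finitely generated. So $\bP_{\le n}$ lies in $\cC_\sS^+$, and $\bP_{\le n}\cong\Phat_{\le n}$ for all $n$. Hence $H_j(\Lambda M)\cong H_j(\Lambda M)^\wedge_\sS$ for all $j$. The relative and equivariant statements follow by the five lemma.
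\end{proof}

Propositions~\ref{prop:natural} and~\ref{prop:universal} combine to give the result on which both main theorems rest.

\begin{theorem}
\label{thm:lift}
Suppose that $R:\cD\to\cB$ is a realization, that $\cC\subseteq\cD(X)$ is admissible, and that $R\cC$ generates $\cC_\sS$ as a thick subcategory. Then $R$ takes $\LL(P_\cC)\in\Pro\cD(\pt)$ to the $\sS$-completed chain complex of $\Lambda M$, compatibly with the circle action, the constant loops and all five operations. \qed
\end{theorem}

\section{Background on Hodge Modules and Motives}
\label{sec:background}

\subsection{Hodge modules}
\label{sec:mhm}

Take $K=\C$ and $\kk=\Q$. We use the following results.

Saito \cite{saito} constructed the six operations on the categories $D^b\MHM(Y)$ of algebraic mixed Hodge modules. They commute with the functor to the underlying complexes of sheaves. The category $\MHM(\pt)$ is the category $\MHS$ of graded polarizable MHS. On a smooth variety, the objects whose underlying complex is a local system are the admissible variations of MHS \cite[Thm.~3.27]{saito}. These include the polarizable variations of Hodge structure with quasi-unipotent local monodromy. The local system that underlies a polarizable variation of Hodge structure is semi-simple \cite[\S1]{deligne:finitude}.

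Tubach \cite{tubach} lifted $Y\mapsto D^b\MHM(Y)$, with its pullbacks, tensor products and forgetful functor, to stable symmetric monoidal $\infty$-categories. He also shows that an object is dualizable if and only if its underlying complex is locally constant.

Thus $\cD(X^S)=D^b\MHM(X^S)$ is a sheaf theory. Here $p_\#=p_!(e)[2e]$ for $p$ of relative dimension $e$, the object $T$ is $\Q(d)[2d]$, and $\tau$ is adjoint to the purity isomorphism $\unit\cong\Delta^!T$. The forgetful functor is a realization $\cD\to\cB$.

\subsection{Motives}
\label{sec:dm}

For a smooth $K$-variety $Y$, let $\cD(Y)$ be the category of compact modules over the motivic cohomology spectrum $H\kk$ in the stable motivic homotopy category of $Y$. We use the following results.

These categories form a functor to stable symmetric monoidal $\infty$-categories. Pullback along a smooth morphism $f$ has a left adjoint $f_\#$ with base change and the projection formula, and the localization and purity theorems hold for closed immersions of smooth varieties. If $f$ is smooth and projective of relative dimension $e$, then $f_\#\unit$ is dualizable, with dual $f_\#\unit(-e)[-2e]$. See \cite{cd} and \cite[\S8]{drew}. Since $K$ has characteristic zero, $\cD(\operatorname{Spec}K)=\DM(K,\kk)$ \cite{ro}.

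Betti realization is symmetric monoidal and commutes with pullback and with $f_\#$ \cite{ayoub:betti}. By localization, it also commutes with $\Delta_\ast$. It takes $H\kk$ to the Eilenberg--Mac~Lane spectrum \cite{levine}, and so takes $H\kk$-modules to complexes of sheaves of $\kk$-modules.

Thus $\cD$, with $T=\kk(d)[2d]$ and $\tau$ the cycle class of the diagonal, is a sheaf theory with a realization $\cD\to\cB$. The object $h(\unit_X)$ is the motive of $X$.

\section{Proofs of Theorems~\ref{thm:hodge} and \ref{thm:motive}}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:hodge}}

We use the theory of Section~\ref{sec:mhm}. Let $\cC$ consist of all objects of $D^b\MHM(X)$ whose underlying complex lies in $\cC_\sS$. It depends only on $\sS$. Its objects are dualizable, and it inherits the other conditions for admissibility from $\cC_\sS$. By semi-simplicity, each simple member of $\sS=\langle\sV\rangle$ is trivial or is a direct summand of a member of $\sV$. So $R\cC$ generates $\cC_\sS$.

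By Theorem~\ref{thm:lift}, the objects $\LL(P_\cC)_{(m)}$ and $\LLbar(P_\cC)_{(m)}$ of $\Pro D^b(\MHS)$ lift the completed chain complexes, and the five operations lift to morphisms between their tensor products. Their homology objects are pro-MHS. The K\"unneth isomorphisms are morphisms of MHS, and only non-negative degrees contribute, by Proposition~\ref{prop:properties}. Since $H_j(A\otimes T)=H_{j-2d}(A)\otimes\Q(d)$, the operations are morphisms with the stated degrees and twists.

It remains to compare with \cite{hain:goldman} when $\sS$ is the unipotent class. Let $V_n$ be the local system on $X^2$ given by the bimodule $\Q\pi/I^n$. By \cite{hz}, it is an admissible variation of MHS whose fiber at $(x,x)$ is the standard MHS on $\Q\pi_1(X,x)/I^n$. It is an iterated extension of constant variations, so it lies in $\cC_2$. The constant paths give a morphism $\Q(0)\to\Delta^\ast V_n$, and hence a morphism $P_\cC\to V_n$. By Proposition~\ref{prop:paths}, its realization is the canonical map $\Phat\to\Q\pi/I^n$. We obtain morphisms of pro-MHS
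$$
H_0\big(\LL(P_\cC)\big)\to H_0\big(h(\Delta^\ast V_n)\big).
$$
By (a), they identify the source with the system formed by the targets. Restricting the unit $\Delta^\ast V_n\to h(\Delta^\ast V_n)$ to $x$ shows that each target is a quotient of $\Q\pi_1(X,x)/I^n$ as a MHS. This is how the MHS on $\Q\lambda(X)^\wedge$ is defined in \cite{hain:goldman}. \qed

\subsection{Proof of Theorem~\ref{thm:motive}}

We use the theory of Section~\ref{sec:dm}. In case (G2), take $\sF$ to be empty. Let $\cC\subseteq\cD(X)$ be the thick subcategory generated by the objects $A$ and $A\otimes f_\#\unit$, where $A\in\DM(K,\kk)$ and $f\in\sF$. Every object of $\DM(K,\kk)$ is dualizable \cite{voevodsky}, so $\cC$ is admissible. The realization of $f_\#\unit$ is the complex of fiberwise chains of $f$, which lies in $\cC_\sS$.

Let $\cT\subseteq\cC_\sS$ be the thick subcategory generated by $R\cC$. By Theorem~\ref{thm:lift}, it is enough to show that $\cT$ contains $\sS$.

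In case (G2), every member of $\sS$ is an iterated extension of constant local systems, so lies in $\cT$.

In case (G1), the complex $R(f_\#\unit)$ is the direct sum of its shifted homology sheaves \cite{deligne:lefschetz}. These are the duals of the $R^if_\ast\Q$, which are semi-simple and self-dual because they are polarizable. So each simple member of $\sS$ is a retract of a shift of an object of $R\cC$.

In case (G3), we first show that $\cT$ contains every finite local system $V$. We may assume that $V$ is an $\F_p[G]$-module, where $G$ is a finite quotient of $\pi$. If $G_p$ is a Sylow $p$-subgroup, then $V$ is a summand of the module induced from its restriction to $G_p$. That module is an iterated extension of copies of $\F_p[G/G_p]$, which is the cone of multiplication by $p$ on $\Z[G/G_p]$. The cover of $M$ with fiber $G/G_p$ is defined over a finite extension of $K$. So $\Z[G/G_p]$ is a summand of $R(f_\#\unit)$ for some finite \'etale $K$-morphism $f$. Therefore $V\in\cT$.

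It follows that non-zero integers act invertibly on the Verdier quotient $\cC_\sS/\cT$. Every member of $\sS$ is an iterated extension of a finite local system and of lattices $V$ in simple members of $\langle\sF\rangle$. For such a lattice, the argument in case (G1) shows that $V\otimes\Q$ is a retract of $A\otimes\Q$ for some $A\in\cT$. As $M$ has the homotopy type of a finite complex, we can clear denominators. So a non-zero multiple of the identity of $V$ factors through $A$. Thus $V$ vanishes in $\cC_\sS/\cT$, and therefore lies in $\cT$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
A local system with finite monodromy is a polarizable variation of Hodge structure of type $(0,0)$. So the class of all $\Q$-local systems is of Hodge type. By (c), the pro-MHS of Theorem~\ref{thm:hodge} have as underlying pro-vector spaces the homology groups of $\Lambda M$, which are finite dimensional. They are therefore MHS.
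\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curve}]
For $d=1$ and $m=0$, the string bracket of a path kernel is a map $\LL\otimes\LL\to\LL\otimes T[-2]$. For $\bP$ it induces the Goldman bracket on $H_0$. For $\Phat$ it therefore induces an extension of the Goldman bracket to $\kk\lambda(X)^\wedge_\sS$. By (a), $\kk\lambda(X)$ is dense in its completion, so the extension is unique and is a Lie bracket. In the Hodge and motivic theories $T[-2]=\kk(1)$, and the remaining assertions follow from Theorems~\ref{thm:hodge} and~\ref{thm:motive}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
The weight filtrations of graded polarizable MHS have splittings over $\Q$ that are natural and compatible with tensor products \cite[\S10.2]{hain:goldman}. Apply one such family of splittings to the morphisms in Theorem~\ref{thm:hodge}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conjugate}]
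Take $K=\C$ and $\kk=\Z$, and let $\sF$ be the set of finite \'etale covers of $X$. The category $\cC$ in the proof of Theorem~\ref{thm:motive} is defined without reference to an embedding of $K$ in $\C$. So is $\LL(P_\cC)$, with its operations. For both of the embeddings $\mathrm{id}$ and $\sigma$, the class (G3) consists of all local systems. By (c) and the five lemma, the mod $\ell$ homology of the two Betti realizations of $\LL(P_\cC)$ is $H_\bdot(\Lambda X;\F_\ell)$ and $H_\bdot(\Lambda X^\sigma;\F_\ell)$, respectively.

Modulo $\ell$, each Betti realization of $\DM(\C,\Z)$ is isomorphic, as a tensor functor, to the \'etale realization \cite[\S3.3]{voevodsky}, \cite{ayoub:etale}. The resulting isomorphism between the two homology groups commutes with all maps that come from morphisms of pro-motives. The scalar in the statement is the one by which it acts on the realization of $\Z(d)$.
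\end{proof}

\end{document}
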